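# The exponent in Wilkie's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb R^n$ be a set of dimension $k$ definable in the real exponential field. We show that the transcendental part of $X$ contains $O((\log H)^{k(k+1)+\epsilon})$ algebraic points of bounded degree and height $\le H$. The exponent depends only on the dimension, and cannot be taken below $k(k+1)/2$. For $k=1$, an exponent below $2$ would prove the real case of the four exponentials conjecture.

**2020 Mathematics Subject Classification:** 11G50, 03C64 (11J81)

## 1. Introduction

Using the method of Bombieri and Pila [7], Pila [18] showed that a nonalgebraic pfaff curve has at most $\exp(5\sqrt{\log H})$ rational points of height $\le H$, once $H$ is large. He knew no example with more than $O(\log H)$ such points. A bound by a power of $\log H$ followed in [19].

Wilkie conjectured [21] a bound of that kind for the transcendental part of every set definable in the real exponential field $\mathbb R_{\exp}$. After work including [20, 5], the conjecture was proved by Binyamini, Novikov and Zak [6]. Binyamini, Carmon and Novikov [4] have made the bound uniform in the complexity of the set.

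In [6, 4] the power of $\log H$ depends on the formula defining the set, in particular on the number of exponentials in it. This paper shows that the dimension alone controls the exponent, and determines the best exponent to within a factor $2$.

**Definition 1.1.** *Definable* means definable in $\mathbb R_{\exp}$ with real parameters. The *algebraic part* of $X\subset\mathbb R^n$ is the union of its connected semialgebraic subsets of positive dimension. Its complement in $X$ is denoted $X^{\rm trans}$.

**Definition 1.2.** Let $X(g,H)$ be the set of $x\in X$ with $[\mathbb Q(x):\mathbb Q]\le g$ whose coordinates have absolute multiplicative height $\le H$. Put $N(X,g,H)=\#X(g,H)$.

**Theorem 1.3.** *Let $X\subset\mathbb R^n$ be definable of dimension $k$. Let $g\ge1$ and $\epsilon>0$. Then, for $H\ge3$,*
$$N(X^{\rm trans},g,H)\le c(X,g,\epsilon)\,(\log H)^{k(k+1)+\epsilon}.$$
*The constant may be taken uniform as $X$ varies in a definable family.*

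Thus the exponent $2+\epsilon$ serves for every definable curve, including the curve $y=\log\log(e^{e^x}+e^x)$ singled out in [18]. The exponent $6+\epsilon$ serves for every definable surface. For the one surface $\log x\log y=\log z$, the exponent obtained in [20] was $44+\epsilon$.

To gauge the exponent, let $V\subset\mathbb R^n$ be a subspace of dimension $k$ with $V\cap\mathbb Q^n=0$, and put $X=\exp V$. Then $X=X^{\rm trans}$ by [1]. A group of algebraic points of rank $r$ in $X$ gives $N(X,g,H)\gg(\log H)^r$ for suitable $g$. So 1.3 gives $r\le k(k+1)$, the real case of a theorem of Emsalem and Waldschmidt (see [24, Ch. 11]). For $k=1$ this is the real six exponentials theorem, and a bound $o((\log H)^2)$ would give the real four exponentials conjecture.

In the other direction there is a standard example from the same theory. Take $V=\{u\in\mathbb R^{k+1}:\sum u_i\log p_i=0\}$, with distinct primes $p_i$. Each skew-symmetric integer matrix $(a_{il})$ gives a rational point $x_i=\prod_l p_l^{a_{il}}$ of $X$. Hence no exponent below $k(k+1)/2$ is possible in 1.3.

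We prove a stronger statement, which says that the points impose almost independent conditions on polynomials of degree $(\log H)^k$. For $S\subset\mathbb C^n$, let $h_S(D)$ be the dimension over $\mathbb Q$ of the space of functions on $S$ given by rational polynomials of degree $\le D$.

**Theorem 1.4.** *Let $X\subset[-1,1]^n$ range over a definable family of sets of dimension $\le k$. Let $g\ge1$ and $\epsilon>0$. There is a constant $c$ such that, for $H\ge3$, $T=\log H$ and every $S\subset X^{\rm trans}(g,H)$,*
$$\#S\le c\,T^\epsilon\min\big(h_S(T^k),\,T^{k(k+1)}\big).$$

The proof compares two ranks as $d$ increases. One is the rank $T^{\eta(d)}$ of the polynomials of degree $T^d$ on $S$ (§4). The other bounds the rank on $S$, to precision $\exp(-T^{d+1})$, of the holomorphic functions on a chart of $X$ (§§3, 5); call it $T^{\rho(d+1)}$. The difference $\rho(d+1)-\eta(d)$ is nonnegative and starts at $k$ or less. It decreases at rate at least $1$ unless $X$ meets the variety interpolating $S$ in unexpectedly large dimension. So this must happen by $d=k$, and then an argument of Ax's type places the points on definable sets of smaller dimension (§§6, 7).

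## 2. A generic point

The maps $x_i\mapsto1/x_i$ preserve degrees, heights and algebraic parts, so 1.3 follows from 1.4. We prove 1.4 by induction on $k$, the case $k=0$ being clear.

By analytic cell decomposition [12] we may assume that each $X$ is an analytic cell of dimension $k\ge1$. If an open subset of $X$ lies in an algebraic set of dimension $k$, then so does $X$, and $X^{\rm trans}$ is empty. So we may also assume that
$$\dim(X\cap W)<k\quad\hbox{for every semialgebraic } W \hbox{ with }\dim W\le k.\tag{1}$$

Suppose 1.4 fails for some $\epsilon_0$. Then there are $X_m,H_m$ and nonempty $S_m$ with $\#S_m>mT_m^{\epsilon_0}\mu_m$, where $\mu_m$ is the minimum in 1.4. Necessarily $T_m\to\infty$. Let $\Sigma$ be the disjoint union of the $S_m$. Call a subset of $\Sigma$ *small* if it has $O(T_m^{\epsilon_0}\mu_m)$ points in $S_m$. Choose an ultrafilter on $\Sigma$ containing no small set, and call its members *large*. We shall produce a set that is both large and small.

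From now on, statements about functions on $\Sigma$ are asserted on a large set. The real functions on $\Sigma$, modulo the ultrafilter, form an ultrapower $\mathbb F$ of $\mathbb R$. The function $T$ is an infinite element of $\mathbb F$; put $L=\log T$. The tautological function gives a point $x\in\mathbb F^n$. Implied constants are ordinary real numbers, and $u\le T^{a+o(1)}$ means that $u\le T^{a+\epsilon}$ for every real $\epsilon>0$.

A *base* is a partition of $\Sigma$ into *parts*, each contained in some $S_m$. An object is *fixed* if it depends only on the part. The fixed numbers form an elementary subfield $K$ of $\mathbb F$. We begin with the base whose parts are the $S_m$, and will refine it.

For real $a\ge0$, let
$$O_a=\{u\in\mathbb F:\log|u|\le T^{a+o(1)}\}.$$
This is a convex valuation ring, with real closed residue field $\kappa_a$. Its maximal ideal consists of the $u$ with $|u|\le\exp(-T^{a+\epsilon})$ for some $\epsilon>0$. Call these *$a$-negligible*, or just *negligible* when $a$ is understood. An element is *null* if it is $a$-negligible for every $a$, and *moderate* if $|u|\le L^{O(1)}$.

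## 3. Charts

This section places $x$, up to a null error, on a holomorphic chart in $k$ variables. It follows the valuation theory of [11] and the preparation theorems of [17, 13]. The observation that only $k$ of the variables in such a preparation matter for interpolation is made, in another form, in [4]. We need the chart to be built from definable functions.

Let $\mathcal C$ be the class of definable real analytic germs at the origin, in any number of variables. It is closed under composition, differentiation, implicit functions, and division when the quotient is analytic. Call a field $\mathbb R\subset F\subset\mathbb F$ *closed* if it is closed under roots of positive elements and under evaluation of germs in $\mathcal C$ at infinitesimals. Write $F\langle y\rangle$ for the closed field generated by $F$ and $y$. We use two known facts.

(A) Let $\mathcal R$ be the real field with the restrictions to compact boxes of all definable analytic functions. Its definable functions are piecewise terms in these functions, division and roots [22, Theorem B]. Functions definable in $(\mathcal R,\exp)$ are piecewise compositions of $\mathcal R$-definable functions, $\exp$ and $\log$ [13]. Hence a closed field that is also closed under $\exp$ and $\log$ is definably closed for $\mathbb R_{\exp}$.

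(B) Let $b$ be a tuple of infinitesimals in a closed field $F$, and let finitely many germs in $\mathcal C$ be given. Then $b=\varphi(b')$, where $b'$ consists of nonzero infinitesimals of $F$ and $\varphi$ is a map in $\mathcal C$ with the following property. Composed with $\varphi$, each given germ becomes zero or a monomial times a unit, and these monomials are linearly ordered by divisibility. This follows from resolution of singularities in $\mathcal C$ [3], by lifting $b$ through the blowings-up and discarding zero coordinates. As analytic germs form a noetherian ring, any ideal generated by germs in $\mathcal C$ can thus be made zero or principal with a monomial generator.

Call $y\ne0$ *new* over $F$ if there is no $r\in F$ with $|y|\asymp r$.

**Lemma 3.1.** *Let $F$ be closed and $y\notin F$.*

*(a) Suppose $y>0$ is new, and call the elements $ry^q$ ($r\in F^\times$, $q\in\mathbb Q$) monomials. Each nonzero element of $F\langle y\rangle$ is a monomial times $f(m_1,\ldots,m_s)$, where $f\in\mathcal C$, $f(0)\ne0$, and the $m_i$ are infinitesimal monomials.*

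*(b) Suppose no translate $y-y^*$ with $y^*\in F$ is new. Then any finitely many nonzero elements of $F\langle y\rangle$ have the form $rf(b,t)$. Here $r\in F$, $f\in\mathcal C$, $f(0)\ne0$, the tuple $b$ consists of infinitesimals of $F$, and $t$ is one infinitesimal element of $F^\times y+F$.*

**Proof.** It suffices to put in the stated form each nonzero value of an arbitrary $f\in\mathcal C$ at arguments of the kind allowed. For then the elements of that form, with $0$, make up a closed field. In (b) a common $t$ can always be used, since of any two choices one is a linear function of the other with bounded coefficients.

(a) Extracting roots, write the value as $f(b,u,u')$, with $b$ in $F$ and with $u,u'$ positive infinitesimal monomials of exponents $1/p$ and $-1/p$. Suppose first that only one of them, say $u$, occurs. Applying (B) to the coefficients of $f$ in $u$ gives
$$f=b^\alpha\Big(\sum_{i<N}f_i(b)u^i+u^N\cdot{\rm unit}\Big).$$
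Monomials with different exponents have different orders of magnitude. So one term dominates, and we are done.

In general $uu'=\sigma^2$ with $\sigma\in F$, and we include $\sigma$ in $b$. There is an expansion
$$f=\sum_{q\ge0}f_q(b)u^q+\sum_{q>0}f_{-q}(b)u'^q+(uu'-\sigma^2)f^*$$
in analytic germs, which need not be definable. By noetherianity, and since the terms have different orders of magnitude, the value of $f$ is $\asymp$ the largest term of the two sums. The germ
$$f(b,\sigma e^t,\sigma e^{-t})=\sum_q f_q\sigma^{|q|}e^{qt}$$
does lie in $\mathcal C$, and it is nonzero. By (B), we may assume that its coefficients in $t$ generate an ideal $(b^\alpha)$, and that $\sigma$ is a product of powers of the $b_i$ times a unit.

Suppose $b_i$ divides $b^\alpha$ but not $\sigma$. Then every $f_q$ vanishes on $b_i=0$. Hence $f^*|_{b_i=0}\in\mathcal C$, and $f-(uu'-\sigma^2)f^*|_{b_i=0}$ is divisible by $b_i$. Replace $f$ by the quotient. After finitely many such steps $b^\alpha$ divides a power of $\sigma$. That power lies in the ideal of the $f_q$. Since $u,u'\ge\sigma^2$, we get $|f(b,u,u')|\ge\sigma^N$ for some $N\ge1$.

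Now $f=f(b,u,0)+f(b,0,u')-f(b,0,0)+uu'\tilde f$ with $\tilde f\in\mathcal C$. Iterating, the value is $f'(b,u)+u'f''(b,u')+\sigma^{2N}f'''(b,u,u')$, with all three germs in $\mathcal C$. The first two terms are zero or of the required form, with different exponents, and the larger dominates the third.

(b) By (B) we may assume that $f(0,t)$ has finite order $N$, and we use induction on $N$. If $N>0$, translate $t$ by an implicit function of $b$ to get $f=\sum_{i\le N-2}f_i(b)t^i+t^N\cdot{\rm unit}$. As $t$ is not new, $t=r(1+t')$ with $r\in F$ and $t'$ infinitesimal. Divide by the largest of $|f_i(b)r^i|$ and $|r^N|$. The result is $\tilde f(b',t')$, where $\tilde f(0,t')$ is a nonzero polynomial in $1+t'$ of degree $\le N$ with no term of degree $N-1$. Its order at $t'=0$ is therefore less than $N$. ∎

Put $\mathcal E(u)=\exp(-e^u)$. Say that an element is *computed* from given moderate elements if, up to a null error, it is obtained from them and from moderate elements of $K$ by finitely many of these operations:

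- sums and products;
- germs in $\mathcal C$, at infinitesimal arguments;
- $\log$, at a positive argument that is not infinitesimal;
- $\mathcal E$.

The operations have moderate values and derivatives, so this notion is transitive.

**Proposition 3.2.** *The coordinates of $x$ are computed from $k$ moderate elements.*

**Proof.** The point $x$ is definable over $K$ and $k$ of its coordinates. So let $F\supset K$ be definably closed, and let $F'\ne F$ be the definable closure of $F$ and one element. It suffices to compute any moderate tuple in $F'$ from moderate elements of $F$ and one element of $F'$. We may divide by a power of $L$ and consider only bounded elements.

Suppose $F_1\supset F$ is closed, and closed under $\log$. If $u\in F_1$ and $e^u\notin F_1$, then $e^u$ is new over $F_1$. By 3.1(a), $F_1\langle e^u\rangle$ is again closed under $\log$. An infinitesimal monomial in it is $\pm e^{-u'}$ with $u'\in F_1$. It is either null or equal to $\pm\mathcal E(\log u')$ with $\log u'$ moderate. So the moderate elements of $F_1\langle e^u\rangle$ are computed from those of $F_1$. By (A) and the exchange property, it now suffices to treat a single such field with $F\subsetneq F_1\subset F'$.

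If some $y\in F'\setminus F$ has no new translate, take $F_1=F\langle y\rangle$ and use 3.1(b).

Otherwise take a new $y_0>0$ in $F'$, and choose $r_i\in F$ successively so that $y_{i+1}=|\log y_i-r_i|$ is new over $F$. Then $y_{i+1}$ is infinite, since $y_i$ is new. Also $y_{i+1}\ll|\log y_i-r|$ for every $r\in F$. A relation $y_i\asymp r\prod_{l>i}y_l^{q_l}$ would give $y_{i+1}\ll\log y_{i+1}$, which is absurd. So each $y_i$ is new over the closed field generated by $F$ and its predecessors. By 3.1(a), the nonzero elements of $F\langle y_0,y_1,\ldots\rangle$ are monomials $r\prod y_i^{q_i}$ times units in infinitesimal monomials. This field is closed under $\log$. If all its infinitesimal monomials outside $F$ are null, it serves as $F_1$.

If not, begin again with $y_0$ new, infinitesimal and not null. Then $y_1\le T^{O(1)}$, so $y_2,y_3,\ldots$ are moderate, and they are computed from $y_2$ and elements of $F$. Take $F_1=F\langle y_2,y_3,\ldots\rangle$. A bounded monomial in it has a moderate coefficient, and for large $C$
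$$\prod y_i^{q_i}=L^C\,\mathcal E\Big(\log\big(C\log L-\sum q_i\log y_i\big)\Big).$$
So every moderate element of $F_1$ is computed from $y_2$ and elements of $F$. ∎

If $C$ is large, all the operations of this computation continue holomorphically when the $k$ inputs vary in complex discs of radius $L^{-C}$, and no intermediate value moves by more than $1/L$. Refine the base, dividing each $S_m$ into $L^{O(1)}$ parts, so that the inputs vary by at most $L^{-C-2}$ on each part. After rescaling we have
$$x=\Phi(\tau)+\hbox{null},\qquad \tau\in\mathbb F^k,\quad|\tau_i|\le1/L.\tag{2}$$
Here $\Phi$ and all the intermediate values are fixed holomorphic functions on the unit polydisc, real at real points and of moderate size.

## 4. Hilbert functions

Let $Y\subset\mathbb C^n$ be a variety over $\mathbb Q$ of pure dimension $j$, and let $D\ge1$. Then $h_Y(D)\ll_n D^j\deg Y$ by Chardin [8]. The same holds for complex polynomials on a complex variety. Suppose further that $Y$ is a union of irreducible components of the zero set of some polynomials of degree $\le D/2n$. Then $h_Y(D)\gg_n D^j\deg Y$ by Chardin and Philippon [9, Corollaire 3].

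**Lemma 4.1.** *There is an integer $C_1=C_1(n,g)$ with the following property. Let $D=T^d$. Let $f_1,\ldots,f_M$ be functions on a subset of $S_m$, each a monomial of degree $\le D$ times an indicator function. Suppose each is uniformly within $e^{-C_1DT}$ of a member of a complex vector space of dimension $r$, where $1\le r\le T^{O(1)}$. If $M\ge C_1r$, then the $f_i$ satisfy a nontrivial linear relation with integer coefficients of size $\le e^{DT}$.*

**Proof.** Take $M=C_1r$. By Liouville's inequality, a nonzero value of such a combination exceeds $e^{-C_2DT}$ in modulus, where $C_2=C_2(n,g)$. There are at least $e^{MDT}$ combinations with coefficients in $[0,e^{DT}]$. They lie within $e^{(2-C_1)DT}$ of a ball of radius $e^{3DT}$ in a real normed space of dimension $\le2r$. This ball is covered by $e^{2r(C_2+4)DT}$ balls of radius $e^{-C_2DT}/4$. For $C_1$ large, two of the combinations therefore coincide. ∎

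A fixed polynomial over $\mathbb Z$ has *level* $\le d$ if its degree is $\le T^{d+o(1)}$ and its coefficients are at most $\exp(T^{d+1+o(1)})$ in modulus. A *system* of level $\le d$ is a fixed finite set of such polynomials, with uniform bounds, all vanishing at $x$.

For $1\le i\le n$, let $\delta_i\in[0,\infty]$ be the infimum of the levels of systems whose zero set has codimension $\ge i$ at $x$. These numbers are a version of the partial degrees in Walsh [25]. Put $\delta_0=0$, $\delta_{n+1}=\infty$, and
$$j(d)=\#\{1\le i\le n:\delta_i>d\},\qquad \eta(d)=\sum_{i=1}^n\min(d,\delta_i)=\int_0^dj.$$

If $\delta_c<\infty$ and $\theta>0$, there is a system
$$Q_1,\ldots,Q_c,\qquad Q_i\hbox{ of level}<\delta_i+\theta,\tag{3}$$
whose zero set has codimension $c$ at $x$. Indeed $\{Q_1=\cdots=Q_{i-1}=0\}$ has $T^{O(1)}$ components. From a system for $\delta_i$, form a combination $Q_i$ of $T^{O(1)}$ members, with coefficients $T^{O(1)}$, that vanishes on a component only if the whole system does.

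For a large set $S$, we write $h_S(D)$ for the Hilbert function of its intersection with the part containing $x$.

**Lemma 4.2.** *(a) For every large $S$ and $d\ge0$ we have $h_S(T^d)\ge T^{\eta(d)-o(1)}$. Given $d$ and $\theta>0$, some large $S$ has $h_S(T^d)\le T^{\eta(d)+\theta}$.*

*(b) If $\delta_i<\infty$, a fixed variety over $\mathbb Q$ of pure codimension $i$ containing $x$ has degree $\ge T^{\delta_1+\cdots+\delta_i-o(1)}$.*

**Proof.** The upper bound follows from (3) and Chardin's estimate. That estimate also shows that the lower bound at $d=\delta_i$ implies (b) for $i$. The lower bound is trivial at $d=0$. By induction and the continuity of $\eta$, it remains to deduce it for $\delta_i<d<\delta_{i+1}$ from (b) for $i$.

Put $D=T^d$. Let $V$ be spanned by the integer polynomials of degree $\le D$, with coefficients at most $e^{DT}$, that vanish on $S$ in the given part. By 4.1, $V$ has codimension $\le C_1h_S(D)$ among the polynomials of degree $\le D$.

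Take a system of level $<d$ with codimension $\ge i$ at $x$. Let $Y$ be the union of those components of its zero set that have codimension $i$ and on which $V$ vanishes. Since $d<\delta_{i+1}$, we have $x\in Y$. Therefore
$$C_1h_S(D)\ge h_Y(D)\gg D^{n-i}\deg Y\ge T^{\eta(d)-o(1)}.\qquad∎$$

Given a refinement of the base, mark its invariants with a prime. Clearly $\delta_i'\le\delta_i$. Let $\beta$ be the infimum of the $\beta_1$ such that some large set meets at most $T^{\beta_1}$ new parts in each old part. Hilbert functions are subadditive, so 4.2(a) gives
$$\eta(d)\le\beta+\eta'(d)\quad\hbox{for all }d.\tag{4}$$
In particular $\delta_i\le\delta_i'+\beta$.

**Lemma 4.3.** *Let $\epsilon>0$. After dividing each part into at most $T^\epsilon$ parts, the following holds for the new base. Whenever $\delta_c+\epsilon<d<\delta_{c+1}$, there is a system $P_1,\ldots,P_c$ of level $\le d$ whose gradients at $x$ are independent.*

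**Proof.** Let $\theta$ be small in terms of $\epsilon$ and $n$. We shall make $O_n(1)$ refinements into $T^{O(\theta)}$ parts, which change the $\delta_i$ by $O(\theta)$. So it suffices to treat in turn each $c$ with $\delta_c+\epsilon/2<\delta_{c+1}$, and to find $P_i$ of level $\le\delta_c+O(\theta)$.

Take (3) and put $\mu=\lceil T^{(c+1)\theta}\rceil$. By Bézout's theorem [15, §12.3], the components of $\{Q=0\}$ of codimension $c$ and multiplicity $\ge\mu$ have total degree $\le T^{\delta_1+\cdots+\delta_c-\theta}$. By 4.2(b), none of them contains $x$.

Suppose $P_1,\ldots,P_i$ have been found, with $i<c$. Their Jacobian minors give polynomial vector fields $\xi_1,\ldots,\xi_{n-i}$ that kill them and are independent at $x$. The polynomials $\xi_1^{\alpha_1}\cdots\xi_{n-i}^{\alpha_{n-i}}Q_l$ with $|\alpha|<\mu$ have level $\le\delta_c+O(\theta)<\delta_{c+1}$.

If these all vanished at $x$, then together with the $P$'s they would vanish on a component $Y$ of $\{Q=0\}$ through $x$. On the manifold $\{P=0\}$ the $Q_l$ would then vanish to order $\mu$ along $Y$. So $Y$ would have multiplicity $\ge\mu$, which is excluded.

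Hence there is a pair $(\alpha,l)$, with $|\alpha|\ge1$ minimal, for which the value at $x$ is nonzero. Refine the base to make this pair fixed. Deleting the leftmost vector field gives $P_{i+1}$. ∎

Call $d$ *good* if it satisfies the inequalities in 4.3 for some $c$ with $0\le c\le n$. Then $x$ is a smooth point of $\{P=0\}$ and lies on a unique component $Y_d$, of dimension $j(d)$. This component need not be fixed. Since $d<\delta_{c+1}$, every system of level $\le d$ vanishes on $Y_d$.

For any $d$, let $E_d\subset\mathbb F$ be the field generated by the $P(x)$ with $P$ of level $\le d$. Let $\mathcal T_d\subset\mathbb F^n$ be the common kernel of the $\nabla P(x)$ for those $P$ with $P(x)=0$. It is defined over $E_d$. We have $\dim\mathcal T_d\ge j(d)$, with equality for good $d$. Each $v\in\mathcal T_d$ gives a *tangent derivation* $P(x)\mapsto\nabla P(x)\cdot v$ from $E_d$ to $\mathbb F$.

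**Lemma 4.4.** *Let $a=d+1$.*

*(a) There is a subfield $K_1\subset K\cap O_a$ containing a representative of every residue class of $K\cap O_a$, such that the field $K_1E_d$ lies in $O_a$. In particular $K_1E_d$ embeds in $\kappa_a$ as an ordered field.*

*(b) Every tangent derivation extends to a derivation of $KE_d$ killing $K$.*

**Proof.** Let $K_0\subset K$ be the field of fixed algebraic numbers of bounded degree and logarithmic height $\le T^{a+o(1)}$. Let $u_1,\ldots,u_s$ lie in the ring generated over $K_0$ by the $P(x)$. Suppose that $\sum r_iu_i$ is negligible, with $r_i\in K$ and $r_1=1$.

On a suitable large set, every determinant formed from the values of the $u_i$ at $s$ points of one part vanishes, by Liouville's inequality. Cramer's rule then gives a linear relation among the $u_i$ over $K_0$.

So $K$ and $K_0E_d$ are linearly disjoint over $K_0$. Also $K_0$ is algebraic over its subfield of fixed rational numbers, which lies in $E_d$ and is killed by tangent derivations. This gives (b).

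For (a), take a maximal subfield $K_1$ of $K\cap O_a$ containing $K_0$. It represents every residue class, because $K$ is real closed. By what was just shown, no nonzero $K_1$-linear combination of the $P(x)$ is negligible. ∎

## 5. The analytic rank

Call a fixed function *tame* if it is holomorphic and $O(1)$ on a polydisc about $0$ whose radius is an ordinary positive real number.

Let $\mathbb A_a\subset\kappa_a$ be the field generated by the residues of the $f(\tau)$, for real tame $f$ in $k$ variables. It contains the residues of $K\cap O_a$. Consider the residues of the gradients $\nabla f(\tau)$ for those $f$ with $f(\tau)$ negligible. Let $\mathcal Z_a\subset\mathbb A_a^k$ be their common kernel, and put
$$\nu(a)=\dim\mathcal Z_a.$$
Each $v\in\mathcal Z_a$ defines a derivation $\partial_v:f(\tau)\mapsto\nabla f(\tau)\cdot v$ of $\mathbb A_a$. The *constants* of $\mathbb A_a$ are the elements killed by every $\partial_v$.

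A *presentation at level $a$* consists of an ordinary integer $N\ge k$ and the following data:

- fixed infinite weights $w_1,\ldots,w_N\le T^{a+o(1)}$ for the coordinates of $\mathbb C^N$;
- tame polynomials $G=(G_1,\ldots,G_{N-k})$, with fixed bounds $m_i\le T^{a+o(1)}$ for their weighted degrees;
- a tame map $\Psi$ from $\mathbb C^N$ to $\mathbb C^k$;
- a point $p$, depending on $x$, such that $|p_l|\le e^{-w_l}$, $G(p)=0$, $\Psi(p)=\tau$, and $\det d(G,\Psi)(p)$ is not $a$-negligible.

Its *cost* is $ka$ plus the limit, along the ultrafilter, of $\log(\prod m_i/\prod w_l)/\log T$. Let $\rho(a)$ be the infimum of the costs.

A presentation at level $a$ is also one at any higher level, so $\rho(a)-ka$ is nonincreasing. Taking $\Psi$ to be the identity and $w_l=\log L$ shows that
$$\rho(a)\le ka.\tag{5}$$
By Cauchy's estimates, if $f$ is tame and $f_U$ is its Taylor polynomial of weighted degree $U$, then
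$$f-f_U\ll e^{-U/4}\quad\hbox{on }\{|p_l|\le e^{-w_l/3}\}.\tag{6}$$

**Lemma 5.1.** *Let $\theta>0$, and let $\Delta\subset\mathbb C^k$ be an ordinary polydisc about $0$. On each part of some large set there is a space of functions, of dimension $\le T^{\rho(a)+(k+1)\theta}$, that approximates $f(\tau)$ to within $\exp(-T^{a+\theta})$ for every holomorphic $f$ bounded by $1$ on $\Delta$.*

**Proof.** Take a presentation of cost $<\rho(a)+\theta$, and apply (6) to $f\circ\Psi$ with $U=5T^{a+\theta}$. The points $p$ lie on the union $Z$ of the $k$-dimensional components of $\{G=0\}$. It suffices to show that the polynomials of weighted degree $\le U$ have rank $r\ll U^k\prod m_i/\prod w_l$ on $Z$. Since $r\ge1$, this bound also shows that $\rho(a)$ is finite.

Round the weights up to integers, and substitute $p_l=q_l^{w_l}+r_l$ with generic $r_l\in\mathbb C$. The preimage of $Z$ has degree $\ll\prod m_i$. Multiply $r$ independent polynomials on $Z$ by the $q^\alpha$ with $0\le\alpha_l<w_l$. This gives $r\prod w_l$ independent polynomials of degree $\ll U$ on the preimage. Chardin's estimate completes the proof. ∎

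The next lemma trades negligible analytic functions for polynomial equations, by a form of Tougeron's implicit function theorem.

**Lemma 5.2.** *For each $a$ and all sufficiently small $\epsilon>0$, we have $\rho(a+\epsilon)\le\rho(a)+\nu(a)\epsilon$.*

**Proof.** Put $c=k-\nu(a)$. Choose tame $f=(f_1,\ldots,f_c)$, negligible at $\tau$, whose Jacobian minor in (say) the first $c$ variables is not negligible there. Let $\epsilon$ be so small that $|f(\tau)|\le e^{-B}$, where $B=T^{a+\epsilon}$. Take any presentation at level $a$, and put $A=T^{a+\theta}$ with $0<\theta<\epsilon$.

Let $\Psi''$ denote the last $k-c$ components of $\Psi$. The tame map $\Theta=(G,f\circ\Psi,\Psi'')$ has nonnegligible Jacobian at $p$. Let $\Theta_0=(G,f_0,\Psi_0'')$ be its Taylor polynomial of weighted degree $100A$, and put $J=\det d\Theta_0$. By (6), $\Theta-\Theta_0$ and its first derivatives are $O(e^{-20A})$ on $\{|q_l|\le e^{-w_l/2}\}$.

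For such $q$, for $|s|<1$, and for $y$ in the unit polydisc of $\mathbb C^c$, consider the equation
$$h=e^{2A}s\,{\rm adj}(d\Theta_0(q))\Big(\Theta_0(q)+(0,e^{-20A}y,0)-\Theta(q+h)+d\Theta_0(q)h\Big).$$
For $|h|\le e^{-10A}$ the bracket is $O(e^{-20A})$, and its derivative in $h$ is $O(e^{-10A})$. So there is a unique solution $h(q,s,y)$ in that ball, and it is holomorphic.

The new presentation has variables $e^{w_l/2}q_l,\ s,\ y_i$, with weights $w_l/3,\ A/2,\ B/2$. Its map is $\Psi^*=\Psi(q+h)$, and its equations $G^*$ are
$$G(q)=0,\qquad f_0(q)=0,\qquad sJ(q)=e^{-2A}.$$
On this variety, the equation for $h$ says that
$$\Theta(q+h)=(0,\ e^{-20A}y,\ \Psi_0''(q)).\tag{7}$$

To find the new point, solve $\Theta_0(q)=(0,0,\Psi''(p))$ by Newton's method, which gives $q-p\ll e^{-19A}$. Put $s=e^{-2A}/J(q)$ and $y=e^{20A}f(\tau)$. These satisfy the bounds required by the weights. By uniqueness $h=p-q$, so $\Psi^*$ takes the value $\tau$.

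The Jacobian of $(G^*,y,\Psi_0'')$ at this point is $\pm J(q)^2\prod e^{-w_l/2}$. By (7), that of $(G^*,\Psi^*)$ is therefore at least $e^{-O(A)}$ in modulus. So we have a presentation at level $a+\epsilon$.

The $c+1$ new equations have weighted degree $O(A)$. Thus $\prod m_i/\prod w_l$ has been multiplied by $O((A/B)^c)$, and the cost has increased by at most $k\epsilon-c(\epsilon-\theta)$. Let $\theta\to0$. ∎

We also need to make constants of $\mathbb A_a$ fixed, without exceeding the analytic rank.

**Lemma 5.3.** *Let $d>0$, $a=d+1$ and $\epsilon>0$. Let $b$ be a finite tuple of constants of $\mathbb A_a$. There is a refinement of the base for which $b$ is the residue of a fixed tuple and, in the notation of (4),*
$$\beta+\eta'(d)\le\rho(a)+\epsilon.$$
*In particular $\eta(d)\le\rho(d+1)$.*

**Proof.** Write $b$ as the residue of $(f/J)(\tau)$, with $f$ and $J$ real and tame and $J(\tau)$ not negligible. Since $b$ is constant, the residue of the gradient of each component of $f/J$ is an $\mathbb A_a$-combination of gradients of negligible functions. Subtract the same combination of those functions, and clear denominators. We may then assume that the vector $F=J\nabla f-f\nabla J$ is negligible at $\tau$. By truncation, we may also assume that $f$ and $J$ are polynomials of degree $T^{O(1)}$, bounded by $1$ on an ordinary polydisc $2\Delta$.

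Put $A_i=T^{a+i\theta}$, with $\theta$ so small that $|F(\tau)|\le e^{-A_3}$. We also have $|J(\tau)|\ge e^{-A_1}$. Refine the base according to the connected component containing $\tau$ of the set
$$\{t\in\Delta:\ |J(t)|>e^{-3A_1},\ |F(t)|<e^{-A_2}\}.$$
Two points of a component are joined within it by a semialgebraic path of degree $T^{O(1)}$ (see [2]). By Crofton's formula the path has length $T^{O(1)}$. So $f/J$ varies negligibly on a component, which proves the first assertion.

Next we approximate the indicator function of a component. Let $\psi$ be smooth, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put $\chi=\psi(e^{A_2}|F|)\big(1-\psi(e^{2A_1}|J|)\big)$ on the component, and $\chi=0$ elsewhere. Set
$$M=\lceil(k+2)A_3/A_1\rceil,\qquad N=4k+9,\qquad \varphi=N\log(|F|^2+e^{-2A_3}).$$
On the support of $\bar\partial\chi$, either $|J|\le e^{-2A_1}$ or $|F|\gg e^{-A_2}$. As $\varphi$ is plurisubharmonic, Hörmander's theorem [16, 4.4.2] gives $u$ with $\bar\partial u=J^M\bar\partial\chi$ and
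$$\int_\Delta|u|^2e^{-\varphi}\ll\int_\Delta|J^M\bar\partial\chi|^2e^{-\varphi}\ll e^{2A_2}\big(e^{2NA_3-4MA_1}+e^{2NA_2}\big).$$
On the ball of radius $e^{-A_3}$ about any of the points $\tau$, the function $\chi$ is constant, $u$ is holomorphic, and $e^{-\varphi}\gg e^{2NA_3}$. The mean value inequality gives
$$|u(\tau)/J(\tau)^M|^2\ll e^{(2k+1)A_3}\big(e^{-2MA_1}+e^{2MA_1-NA_3}\big)\ll e^{-3A_3}.$$
So $I=J^M\chi-u$ is holomorphic, of size $e^{O(A_3)}$ on $\frac12\Delta$, and $(I/J^M)(\tau)$ approximates the indicator function.

By (2), the product of a monomial $x^\alpha$ of degree $\le T^d$ with the indicator function of a new part is within $e^{-A_3}$ of $(\Phi^\alpha I/J^M)(\tau)$. Apply 5.1, with $4\theta$, to the numerators $\Phi^\alpha I$, and then apply 4.1. For some large $S$, the sum of $h_S(T^d)$ over the new parts of each old part is thus at most $T^{\rho(a)+O(\theta)}$. By 4.2(a), the new parts contributing at least $T^{\eta'(d)-\theta}$ make up a large set. Hence $\beta+\eta'(d)\le\rho(a)+O(\theta)$. The last assertion follows from (4). ∎

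## 6. Elementary forms

An *elementary form* is a Kähler differential $dz+\sum\gamma_l\,dw_l/w_l$. The $\gamma_l$ are its *coefficients*. Replacing the $w_l$ by products of powers, we can always make them linearly independent over $\mathbb Q$.

We use the following lemma of Ax ([1, Lemma 4]; see also [23]). *If the $\gamma_l$ lie in a subfield $E$ of a field $F$ of characteristic zero, are linearly independent over $\mathbb Q$, and the form vanishes in $\Omega_{F/E}$, then $z$ and the $w_l$ are algebraic over $E$.*

A derivation $\partial$ acts on differentials by $\mathcal L_\partial(u\,dv)=\partial u\,dv+u\,d\partial v$. The next argument is also in essence Ax's.

**Lemma 6.1.** *Let $\mathcal D$ be a set of derivations of a field $F$ of characteristic zero, with field of constants $C$. Let $C\subset E\subset F$. Let $\mathcal M\subset\Omega_{F/C}$ be spanned by elementary forms that have coefficients in $C$ and are annihilated by $\mathcal D$. Let $\mathcal N$ be a subspace of the span of $dE$, stable under $\mathcal L_\partial$ for all $\partial\in\mathcal D$. Then $\mathcal M\cap\mathcal N$ is spanned by elementary forms with coefficients in $C$ and with $z,w_l$ algebraic over $E$.*

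**Proof.** Each of the given forms $\omega$ has $\mathcal L_\partial\omega=d(\omega(\partial))=0$. Take finitely many independent ones, and write a basis for the intersection of their span with $\mathcal N$ in reduced echelon form. Stability shows that the entries are constant. So the basis consists of elementary forms with coefficients in $C$. These vanish in $\Omega_{F/E}$, and Ax's lemma applies. ∎

For a function $f$ and a point $p$ write
$$\vartheta_f(p)=d(f(p))-\sum_i f_i(p)\,dp_i,$$
where the $f_i$ are the partial derivatives. In $\kappa_a$, the values are to be replaced by their residues. If $\partial$ obeys the chain rule for $f$ and the $f_i$, then
$$\mathcal L_\partial\vartheta_f(p)=\sum_i\partial p_i\;\vartheta_{f_i}(p).\tag{8}$$

**Lemma 6.2.** *Let $p$ be a tuple of infinitesimals. Let $E$ be the real closure in $\kappa_a$ of the field generated by the residues of the $f(p)$, $f\in\mathcal C$. Then the span of the $\vartheta_f(p)$ in $\Omega_{E/\mathbb R}$ is spanned by elementary forms with real coefficients.*

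**Proof.** The structure $\mathcal R$ is polynomially bounded. So by [10] some elementary $\mathcal R$-substructure contained in $O_a$, and containing $\mathbb R$, maps isomorphically onto $\kappa_a$. Replacing $p$ by its representative there changes no residue, and identifies $E$ with a subfield of $\mathbb F$.

Let $\mathcal M\subset\Omega_{\mathbb F/\mathbb R}$ be spanned by the forms $dz-d(e^z)/e^z$, and let $\mathcal D$ be its annihilator. By Wilkie's theorem [26], $\mathcal D$ consists exactly of the derivations over $\mathbb R$ that obey the chain rule for all definable $C^1$ functions; see [14, §2]. Its field of constants is the definable closure of $\mathbb R$, which is $\mathbb R$. The span $\mathcal N$ of the $\vartheta_f(p)$ thus lies in $\mathcal M$, and it is stable by (8). Apply 6.1. ∎

By 4.4(a) and (2), we may regard $E_d$ as a subfield of $\mathbb A_{d+1}$.

**Proposition 6.3.** *Suppose $d$ is good, $a=d+1$, and $\nu(a)\ge j(d)$. There are a finite tuple $b$ of constants of $\mathbb A_a$ and finitely many elementary forms $\omega_i$ over the real closure $F$ of $E_d(b)$, with coefficients algebraic over $\mathbb Q(b)$, such that in $\Omega_{F/\mathbb Q(b)}$:*

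*(i) each $\omega_i$ is in the span of the $\vartheta_P(x)$ with $P$ of level $\le d$;*

*(ii) $dx_1,\ldots,dx_n$ span a space of dimension $\le k$ modulo the $\omega_i$.*

**Proof.** Work in the real closure of $\mathbb A_a$, with the derivations $\partial_v$, and with differentials over their field of constants $C$. Let $\mathcal M$ be spanned by all elementary forms with coefficients in $C$ that the $\partial_v$ annihilate. Let $\mathcal N$ be spanned by the $\vartheta_P(x)$. It is stable by (8).

We claim that $\vartheta_u(\tau)\in\mathcal M$ for every intermediate value $u$ in the computation of $\Phi$. This is clear for inputs and fixed numbers, and it passes to sums and products. For a germ in $\mathcal C$ it follows from 6.2. For $u=\log w$, use the form $du-dw/w$. Now let $u=\mathcal E(z)$ and $w=e^z$. If $u(\tau)$ is negligible then so is its gradient, and $\vartheta_u(\tau)=0$. Otherwise use $dz-dw/w$ and $dw+du/u$. This proves the claim, so that
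$$dx\equiv\Phi'(\tau)\,d\tau\pmod{\mathcal M}.$$

If $P$ has level $\le d$ and $P(x)=0$, then $P\circ\Phi$ is negligible at $\tau$. Hence $\Phi'(\tau)$ maps $\mathcal Z_a$ into $\mathcal T_d$, where all the matrices and spaces are read in $\kappa_a$. It follows that
$$\dim\big({\rm im}\,\Phi'(\tau)+\mathcal T_d\big)\le k+j(d)-\nu(a)\le k.$$
For every covector $\lambda$ killing this sum, $\lambda\cdot dx$ lies in $\mathcal M\cap\mathcal N$. Now apply 6.1 with $E=CE_d$. Only finitely many forms and finitely many elements of $C$ are involved, and $C$ is algebraic over the constants of $\mathbb A_a$. ∎

## 7. Proof of the theorem

The last lemma turns elementary forms into definable sets of smaller dimension.

**Lemma 7.1.** *Let $d$ be good. Let $b\in\mathbb F^s$ be algebraically independent over $E_d$, and let $F$ be the real closure of $E_d(b)$ in $\mathbb F$. Extend the tangent derivations to $F$ so as to kill $b$. Suppose they annihilate certain elementary forms $\omega_i$ and kill their coefficients. Suppose also that $dx_1,\ldots,dx_n$ span a space of dimension $\le k$ in $\Omega_{F/\mathbb Q(b)}$ modulo the $\omega_i$.*

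*Then there are a large set $S$ and a definable family of sets of dimension $<k$ with the following property. The points of $S$ with a given part and a given $Y_d$ lie in a single member $X'\subset X$ of the family.*

**Proof.** Write $Y=Y_d$. Let $\partial_1,\ldots,\partial_j$ be the tangent derivations dual to $j=j(d)$ of the $x_i$ that are local coordinates on $Y$ at $x$.

Each element of $E_d$ is the value at $x$ of a fixed rational function, and every relation among such values holds identically on $Y$. So each $u\in F$ determines a Nash germ $u(y,b')$ on $Y(\mathbb R)\times\mathbb R^s$ at $(x,b)$, namely the appropriate root of its minimal polynomial. This correspondence respects the field operations and the $\partial_i$.

For $b'$ near $b$, the forms $\omega_i$ thus become vanishing elementary forms on $Y$ with real coefficients. By Ax's lemma, each $z$ occurring in them is constant along $Y$.

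Let $w=(w_1,\ldots,w_r)$ list the other functions occurring, taken positive. Consider the vectors $\gamma\in F^r$ orthogonal to $(\partial_iw_l/w_l)_l$ and to all its derivatives, for every $i$. They form a space stable under the $\partial_i$. So the reduced echelon matrix $\Gamma$ whose rows span it is constant. For $b'$ near $b$, the rows of $\Gamma(b')$ are relations among the $d\log w_l(\cdot,b')$ on $Y$. They span all the real relations, because a suitable minor of derivatives is nonzero. By Ax's lemma, the space of relations is spanned by integer vectors. Hence $\Gamma(b')$ has rational entries. It is therefore independent of $b'$, and so $\Gamma$ is algebraic over $E_d$.

Let $z$ now list the previous $z$'s together with the entries of $\Gamma$. Choose a finite tuple $p$ in $E_d$, including $x$, so that the minimal polynomials of the entries of $z$ and $w$ may be taken over $\mathbb Q[p,b]$, and those of $\Gamma$ over $\mathbb Q[p]$. Let $V$ be the locus of $p$ over $\mathbb Q$.

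The point $(p,b)$ is generic in $V\times\mathbb R^s$. So it lies in a smooth open semialgebraic subset $U$, defined over $\mathbb Q$, on which $z$ and $w>0$ are Nash functions. We may assume that on $U$ the maps $(b,z,\Gamma\log w)$ and $(b,z,\Gamma\log w,x)$ have constant ranks. By hypothesis these ranks differ by at most $k$. Hence the sets
$$W(b',\zeta,\lambda)=\{x(p'):\ (p',b')\in U,\ z(p',b')=\zeta,\ (\Gamma\log w)(p',b')=\lambda\}$$
form a definable family of sets of dimension $\le k$. Such a set is semialgebraic whenever the entries of $\zeta$ corresponding to $\Gamma$ are rational.

Take $S$ so that all of the above holds on it. Require also that the leading coefficients of the minimal polynomials, and the constant terms of those of the $w_l$, do not vanish on $S$. Fix a part, a component $Y$, and one point $x_0\in S$ belonging to them. Put $p_0=p(x_0)$. Call $b'$ *admissible* if those coefficients do not vanish at $(p_0,b')$. This is a nonempty Zariski open condition.

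Let $x$ be another such point, and let $b'$ be admissible and near $b(x)$. Then $x\in W(b',\zeta,\lambda)$, where $\zeta=z(x,b')$ and $\lambda=\Gamma\log w(x,b')$. We show that $\zeta$ and $\lambda$ can be read off at $x_0$.

Since $z(\cdot,b')$ is constant and $Y$ is irreducible, the entries of $\zeta$ are roots of their minimal polynomials specialized at $(p_0,b')$. In particular $\Gamma$ lies in a set $\mathcal G$ of rational matrices, of bounded size, determined by $p_0$.

Next, the Zariski closure of the graph of $w(\cdot,b')$ is irreducible, and it is finite and surjective over a Zariski neighbourhood of $x_0$ in $Y$. The products of powers of the $w_l$ given by integer multiples of the rows of $\Gamma$ are constant on it. So $\lambda=\Gamma\log|w^*|$, where the $w_l^*$ are complex roots of the minimal polynomials of the $w_l$ specialized at $(p_0,b')$.

For each admissible $b'$ there are thus boundedly many candidates $(\zeta,\lambda)$, uniformly definable from $p_0$, $\mathcal G$ and $b'$. Let $X'$ be the set of points of $X$ that lie in some candidate $W(b',\zeta,\lambda)$ for every $b'$ in some nonempty open set. It belongs to a definable family, and it contains all the points in question. Taking $b'$ rational, it is covered by countably many sets $X\cap W$ with $W$ semialgebraic of dimension $\le k$. By (1) and Baire's theorem, $\dim X'<k$. ∎

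**Proof of 1.4.** Let $\epsilon>0$. The constants implied in $O(\epsilon)$ will depend only on $n$. Refine the base as in (2), and then as in 4.3. The $d>0$ that are not good form a set of measure $O(\epsilon)$.

By 5.3 and (5), the function $\rho(d+1)-\eta(d)$ is nonnegative for $d>0$ and is at most $k$ at $d=0$. It is the sum of a nonincreasing function and a Lipschitz function, so its increments are at most the integrals of its derivative. By 5.2, that derivative is at most $\nu(d+1)-j(d)$ almost everywhere. This bound is always $\le k$, and it is $\le-1$ unless $\nu(d+1)\ge j(d)$.

So there are good $d$ with $\nu(d+1)\ge j(d)$. Choose such a $d_0$ within $\epsilon$ of their infimum. Then
$$0\le\rho(d_0+1)-\eta(d_0)\le k-d_0+O(\epsilon).$$

Apply 6.3 at $d_0$, and apply 5.3 to the resulting constants $b$. This gives an auxiliary refinement of the base, whose objects we mark with primes. By (4), the function $\beta+\eta'(d)-\eta(d)$ is nonnegative. At $d_0$ it is at most $k-d_0+O(\epsilon)$, and its derivative $j'(d)-j(d)$ is an integer $\le0$. Hence there is a good $d_1$ with
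$$d_0\le d_1\le k+O(\epsilon),\qquad j'(d_1)=j(d_1).$$
Since $\mathcal T'_{d_1}\subset\mathcal T_{d_1}$ and $\dim\mathcal T'_{d_1}\ge j'(d_1)$, these two spaces are equal.

By 4.4(a), for the auxiliary base at level $d_0$, we can lift $b$ to a tuple $\tilde b$ in $K'$ so that $E_{d_0}(\tilde b)\cong E_{d_0}(b)$ as ordered fields. The forms $\omega_i$ therefore transfer to $\mathbb F$. By 4.4(b), for the auxiliary base at level $d_1$, every tangent derivation of $E_{d_1}$ extends so as to kill $\tilde b$. By 6.3(i) it then annihilates the $\omega_i$.

Choose from $\tilde b$ a transcendence basis over $E_{d_1}$, and add the differentials of the other entries to the $\omega_i$. The hypotheses of 7.1 now hold at $d_1$ for the unprimed base. We have no further use for the auxiliary base.

Choose a good $d_2$ with $\max(k,d_1)<d_2\le k+O(\epsilon)$. Put $j=j(d_2)$ and $c=n-j$. We have $Y_{d_2}\subset Y_{d_1}$, and within a part the former determines the latter. So, on a large set $S$, the points with a given part and a given $Y=Y_{d_2}$ lie in a set $X'\subset X$ of dimension $<k$, taken from one definable family. They lie in its transcendental part.

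The component $Y$ is defined over $\mathbb Q(x)$, so it has at most $g$ conjugates. By the inductive hypothesis and Chardin's estimate, the number of these points is
$$\ll T^\epsilon\,T^{kj}\deg Y.$$
The varieties $Y$ belonging to one part are components of the zero set of (3), taken with $\theta=\epsilon$. So their degrees add up to at most $T^{\delta_1+\cdots+\delta_c+n\epsilon}$. Each $S_m$ has at most $T^{2\epsilon}$ parts. Therefore
$$\#(S\cap S_m)\ll T^{\eta(d_2)+O(\epsilon)}\le T^{\eta(k)+O(\epsilon)}.$$

Now $T^{\eta(k)-\epsilon}\le h_{S_m}(T^k)$ by 4.2(a). Also $\eta(k)\le\rho(k+1)\le k(k+1)$ by 5.3 and (5). If $\epsilon$ is sufficiently small in terms of $\epsilon_0$ and $n$, the large set $S$ is therefore small. This contradiction proves 1.4, and with it 1.3. ∎

**Remarks 7.2.**

1. The proof does not give the constant in 1.3 explicitly, nor its dependence on $g$. The bounds in [6, 4] are polynomial in $g$, and in that respect they are not contained in 1.3.

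2. Properties special to the exponential function are used in §3 and in 6.2. The theorem covers the pfaff curves and manifolds definable in $\mathbb R_{\exp}$. Nothing is claimed here for arbitrary pfaffian chains.
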